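# The central limit theorem implies the local limit theorem for stationary mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local limit theorem for strictly stationary mixing sequences, with no Markov property, spectral gap or conditional Cramér condition. It holds under the classical strong mixing conditions for the central limit theorem. It also holds for every integrable ψ-mixing sequence that satisfies the central limit theorem, with no mixing rate, and for absolutely regular sequences under a rate that we show to be sharp. The only obstruction is arithmetic, and we determine the local asymptotics in its presence too. The same method gives the optimal Berry–Esseen rate $n^{-1/2}$ and the first Edgeworth correction under rapid strong mixing.

## 1. Introduction

Let $(X_k)_{k\in\mathbb Z}$ be a strictly stationary real sequence. Put $S_n=X_1+\dots+X_n$ and $\varphi_n(t)=Ee^{itS_n}$. Let $\mathfrak n$ and $\Phi$ be the standard normal density and distribution function. The sequence is *strongly mixing* if
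$$\alpha(n)=\sup\{|P(A\cap B)-P(A)P(B)|:\ A\in\sigma(X_j,j\le0),\ B\in\sigma(X_j,j\ge n)\}\to0 .$$

### Previous results

The central limit theorem (CLT) needs only moments and mixing. Suppose that $EX_0=0$ and
$$\sum_n\int_0^{\alpha(n)}Q(u)^2\,du<\infty, \tag{1}$$
where $Q$ is the upper-tail quantile function of $|X_0|$. Then $ES_n^2/n\to\sigma^2$ and $S_n/\sqrt n\Rightarrow N(0,\sigma^2)$. This theorem of Doukhan, Massart and Rio [DMR] sharpens Ibragimov's [I1]. For bounded variables, (1) reads $\sum\alpha(n)<\infty$.

Local limit theorems for dependent sequences have required additional structure.

* The spectral method treats Markov chains and dynamical systems with suitable transfer operators [N, GuH, AD, HP, FHL].
* Merlevède, M. Peligrad and C. Peligrad treat ψ-mixing and lower ψ-mixing Markov chains, allowing infinite variance [MPP1, MPP2].
* Dolgopyat and Sarig [DS] treat uniformly elliptic inhomogeneous chains. Hafouta, Pathirana and Williams [HPW] treat chains with a lower Doeblin condition.
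* The expansions of Götze and Hipp [GH] for strongly mixing sequences assume an approximate Markov property and a conditional Cramér condition.

I know of no general local limit theorem based on mixing alone, even for bounded stationary 1-dependent sequences.

The situation is similar for the Berry–Esseen theorem. Under exponential strong mixing and third moments, Tikhomirov [T] obtained the rate $n^{-1/2}\log^2n$. The rate $n^{-1/2}$ is known, under suitable conditions, for Harris chains [Bo], bounded uniformly mixing sequences [Ri], and functions of independent innovations [J1, J2]. To my knowledge it was not known for general bounded sequences with exponential strong mixing.

### New results

Let $\nu_n$ be the joint law of $(X_j)_{j\le0}$ and $(X_j)_{j\ge n}$, and let $\nu_n^\otimes$ be the product of its two marginals. For $\kappa\ge1$ put
$$\beta_\kappa(n)=\sup_E\big(\nu_n(E)-\kappa\,\nu_n^\otimes(E)\big).$$
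Thus $\beta_1=\beta$ is the usual coefficient of absolute regularity. For a ψ-mixing sequence, $\beta_2(n)=0$ for all large $n$: the inequality $\nu_n\le2\nu_n^\otimes$ holds on rectangles, and hence on all measurable sets.

Realize the sequence on $\mathbb R^{\mathbb Z}$ with the shift $T$. Let $H$ be the group of those $t\in\mathbb R$ for which
$$e^{itX_1}=\lambda\,h\cdot\overline{h\circ T}\quad\text{a.s.} \tag{2}$$
for some constant $\lambda$ and measurable $h$ with $|\lambda|=|h|=1$.

**Theorem 1.** *Let $(X_k)$ be strictly stationary and strongly mixing, with $E|X_0|<\infty$. Suppose that $S_n/b_n\Rightarrow N(0,1)$ for some $0<b_n\to\infty$. Assume one of the following:*

* **(α)** *$\sum_n\alpha(n)<\infty$, $b_n=\sigma\sqrt n$, and $ES_n^2=O(n)$;*
* **(β)** *$\beta_\kappa(n)=o(1/b_n)$ for some $\kappa\ge1$.*

*Then $H=\{0\}$ or $H=(2\pi/d)\mathbb Z$ for some $d>0$. For every $D>0$,*
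$$\lim_{a\to\infty}\limsup_{n\to\infty}\ b_n\int_{|t|\le D,\ \operatorname{dist}(t,H)\ge a/b_n}|\varphi_n(t)|\,dt=0. \tag{3}$$
*For every continuous, compactly supported $F$,*
$$\sup_{x\in\mathbb R}\big|\,b_nEF(S_n-x)-\mathfrak n(x/b_n)\,EF^H(S_n-x)\big|\to0. \tag{4}$$
*Here $F^H\equiv\int F$ if $H=\{0\}$, and $F^H(y)=d\sum_{k\in\mathbb Z}F(y+kd)$ otherwise.*

The theorem applies to every centered sequence satisfying (1) with $\sigma>0$. In particular it applies to centered $m$-dependent sequences with finite variance and $\sigma>0$. It also applies to every integrable ψ-mixing sequence satisfying the CLT. It gives necessary and sufficient conditions of the kind known for independent summands [Ro].

**Corollary 2.** *Assume the hypotheses of Theorem 1.*

*(a) The non-lattice local limit theorem,*
$$\sup_x\Big|b_nEF(S_n-x)-\mathfrak n(x/b_n)\int F\Big|\to0\quad\text{for all }F\in C_c(\mathbb R),$$
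*holds if and only if $\varphi_n(t)\to0$ for every $t\ne0$.*

*(b) If $X_0$ is integer-valued, then $\sup_{x\in\mathbb Z}|b_nP(S_n=x)-\mathfrak n(x/b_n)|\to0$ if and only if $S_n$ is asymptotically uniform modulo every positive integer.*

*(c) If the maximal correlation between $\sigma(X_j,j\le0)$ and $\sigma(X_j,j\ge1)$ is less than $1$, then $H=\{t:|\varphi_1(t)|=1\}$. In that case a non-lattice marginal suffices for the local limit theorem in (a).*

A stationary chain whose kernel dominates $c$ times its invariant law has $\beta(n)\le(1-c)^n$ and maximal correlation at most $1-c$ [MPP2]. So (c) contains the stationary Gaussian non-lattice theorems of [MPP1, MPP2], including the case of infinite variance.

The rate in (β) is sharp.

**Proposition 3.** *There is a stationary sequence with values in $\{-1,0,1\}$ and $\beta(n)=O(n^{-1/2})$ that satisfies the CLT with $b_n=\sigma\sqrt n$, has sums asymptotically uniform modulo every integer, and fails the local limit theorem.*

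**Theorem 4.** *Let $(X_k)$ be strictly stationary and centered, with $E|X_0|^p<\infty$ for some $p>3$. Suppose that $\alpha(n)$ decays faster than every power of $n$, and that $\sigma^2=\sum_{k\in\mathbb Z}EX_0X_k>0$. Then*
$$\sup_x|P(S_n\le x\sigma\sqrt n)-\Phi(x)|=O(n^{-1/2}).$$
*If moreover $\varphi_n(t)\to0$ for every $t\neq0$, then uniformly in $x$,*
$$P(S_n\le x\sigma\sqrt n)=\Phi(x)+\frac{\mu\,(1-x^2)\,\mathfrak n(x)}{6\sigma^3\sqrt n}+o(n^{-1/2}),\qquad \mu=\sum_{j,k\in\mathbb Z}EX_0X_jX_k .$$

The proofs use stationarity essentially, so the results do not contain the inhomogeneous theorems cited above. I do not know whether summability in (α) can be weakened to $\alpha(n)=o(n^{-1/2})$.

### Method

Mixing gives approximate independence only across gaps, and discarding the terms in a gap destroys local information. We avoid this with a sliding window. The sums $X_{k+1}+\dots+X_{k+n}$, for $1\le k\le n/2$, all have the same law. When their exponentials are averaged, the common middle part factors out as a number of modulus one. What remains depends only on two distant blocks.

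In case (α) this leads to $|\varphi_n(t)|\le C/(\sqrt n\,\operatorname{dist}(t,H))$, which misses (3) by a logarithm. We recover the loss by showing that the middle part is unlikely to land where the ends put their energy.

The averaging is in the spirit of van der Corput's inequality. Equation (2) is the standard periodicity condition [GuH, AD]. The block recursion in Lemma 9 is modelled on variance estimates under ρ-mixing [I2]. The low-frequency part of Theorem 4 uses Tikhomirov's method [T].

## 2. Preliminaries

Sections 2–6 assume the hypotheses of Theorem 1. In case (α) we set $\kappa=1$. Fix $D\ge1$. Constants $C$ may depend on the process and on $D$.

Write $S(j,k]=X_{j+1}+\dots+X_k$. Put $S_k=-S(k,0]$ for $k\le0$, so that $\varphi_{-j}=\overline{\varphi_j}$. Let
$$\mathcal P_k=\sigma(X_j,j\le k),\qquad \mathcal F_k=\sigma(X_j,j>k),$$
both completed. Strong mixing implies that $T$ is mixing and that $\bigcap\mathcal P_k$ and $\bigcap\mathcal F_k$ are trivial.

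Consider $k$ blocks of coordinates, indexed by intervals at mutual distance at least $g$. Let $E^\otimes$ denote expectation when the blocks are made independent, each keeping its law. If $Y_i$ is a complex function of the $i$th block and $|Y_i|\le1$, the standard covariance inequality [IL] gives
$$\Big|E\prod Y_i-\prod EY_i\Big|\le16(k-1)\alpha(g). \tag{5}$$
If $0\le Y\le1$ is any function of the blocks, then
$$EY\le\kappa E^\otimes Y+\beta_\kappa(g)\quad(k=2),\qquad EY\le\kappa^2E^\otimes Y+(1+\kappa)\beta_\kappa(g)\quad(k=3). \tag{6}$$
The first bound follows by integrating over the level sets of $Y$. The second follows by applying the first twice.

We also use Esseen's concentration inequality [P]: for every real random variable $Y$,
$$\sup_zP(|Y-z|\le R)\le CR\int_{|t|\le1/R}|Ee^{itY}|\,dt. \tag{7}$$

The next lemma is essentially classical [IL, Theorem 18.1.1].

**Lemma 5.** *For $\varepsilon>0$ and $1\le m\le n$,*
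$$C_\varepsilon^{-1}(n/m)^{1/2-\varepsilon}\le b_n/b_m\le C_\varepsilon(n/m)^{1/2+\varepsilon}.$$

*Proof.* Let $m+n\to\infty$ and $s^2=b_m^2+b_n^2$. For fixed $g$, the difference $S_{m+n}-S_m-S(m+g,m+g+n]$ is tight. Apply (5), and then let $g\to\infty$. This gives
$$\varphi_{m+n}(t/s)=\varphi_m(t/s)\varphi_n(t/s)+o(1)\to e^{-t^2/2}.$$
Hence $b_{m+n}^2\sim b_m^2+b_n^2$. In particular $b_{2n}/b_n\to\sqrt2$, and $b_m\le Cb_n$ for $m\le n$. Repeated doubling gives the claim. ∎

**Lemma 6.** *Fix $a>0$. Uniformly over $|s|\le a$, $\mathcal P_0$-measurable $u$ and $\mathcal F_n$-measurable $v$ with $|u|,|v|\le1$,*
$$E[u\,e^{isS_n/b_n}v]=Eu\,Ev\,e^{-s^2/2}+o(1).$$

*Proof.* Replacing $S_n$ by $S(g,n-g]$ costs at most $2aE|S_g|/b_n$. Factorizing the new expectation costs at most $32\alpha(g)$. Let $n\to\infty$ and then $g\to\infty$. ∎

## 3. The periodic frequencies

Define
$$\Gamma_n(t)=\sup\big|E[u\,e^{itS_n}v]\big|,$$
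where $u,v$ range as in Lemma 6. This is continuous and even in $t$. It is nonincreasing in $n$, because $e^{itX_{n+1}}$ can be absorbed into $v$.

**Lemma 7.** *If $t\notin H$, then $\Gamma_n(t)\to0$. If $t\in H$, then the function $h$ in (2) is both $\mathcal P_0$-measurable and $\mathcal F_0$-measurable, and $\Gamma_n(t+s)=\Gamma_n(s)$ for all $s$.*

*Proof.* Suppose first that $\inf_n\Gamma_n(t)>c>0$. Put $W_k=e^{itS_k}$ and
$$\mathcal H_k^-=W_kL^2(\mathcal P_k),\qquad \mathcal H_k^+=W_kL^2(\mathcal F_k),\qquad \mathcal H^\pm=\bigcap_{k\in\mathbb Z}\mathcal H_k^\pm .$$
The closed subspaces $\mathcal H_k^-$ increase with $k$, and the $\mathcal H_k^+$ decrease.

By stationarity and $\Gamma_{2j}(t)>c$, there are $\xi_j\in\mathcal H_{-j}^-$ and $\zeta_j\in\mathcal H_j^+$, bounded by $1$, such that $Y_j=\zeta_j\bar\xi_j$ satisfies $|EY_j|\ge c$. For $k\ge j$, the product $\zeta_j\bar\zeta_k$ is $\mathcal F_j$-measurable and $\bar\xi_j\xi_k$ is $\mathcal P_{-j}$-measurable. Therefore
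$$\big|E[Y_j\bar Y_k]-E[\zeta_j\bar\zeta_k]\,E[\bar\xi_j\xi_k]\big|\le16\alpha(2j).$$
Pass to a subsequence along which $Y_j,\xi_j,\zeta_j$ converge weakly in $L^2$ to $Y,\xi,\zeta$. Letting $k\to\infty$ and then $j\to\infty$ gives
$$\|\xi\|_2\|\zeta\|_2=\|Y\|_2\ge c.$$
Since $\xi\in\mathcal H^-$ and $\zeta\in\mathcal H^+$, both spaces are nonzero.

If $\xi',\xi''\in\mathcal H^-$, then $\xi'\overline{\xi''}$ is measurable for every $\mathcal P_k$, and so is constant. Thus $\mathcal H^-$ is spanned by one function of modulus one. The same holds for $\mathcal H^+$.

The isometry $f\mapsto e^{itX_1}f\circ T$ maps $\mathcal H_k^\pm$ into $\mathcal H_{k+1}^\pm$, so it preserves $\mathcal H^\pm$. Both spanning functions therefore solve (2), and $t\in H$. The ratio of any two solutions of (2) is an eigenfunction of the mixing map $T$, hence a constant. So every solution lies in
$$\mathcal H_0^-\cap\mathcal H_0^+=L^2(\mathcal P_0)\cap L^2(\mathcal F_0).$$

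Conversely, let $t\in H$, so that
$$e^{itS_n}=\lambda^n\,h\cdot\overline{h\circ T^n}. \tag{8}$$
Choose $h'$ depending only on $(X_j)_{-m<j\le m}$, with $|h'|\le1$ and $E|h-h'|\le1/4$. Then $|E[\overline{h'}\,e^{itS_n}\,h'\circ T^n]|\ge1/2$. Hence $\Gamma_{n-2m}(t)\ge1/2$ for all $n>2m$, and the first part applies. Finally, (8) and the measurability of $h$ give $\Gamma_n(t+s)=\Gamma_n(s)$. ∎

Write $\langle t\rangle=\operatorname{dist}(t,H)$. For $0<r\le D$ let
$$L(r)=\min\{n\ge1:b_n\ge1/r\}.$$
By Lemma 5, $1\le rb_{L(r)}\le C$.

**Lemma 8.** *The group $H$ is discrete. For every $\varepsilon>0$ there is an integer $\Lambda$ such that $\Gamma_n(t)\le\varepsilon$ whenever $|t|\le D$, $t\notin H$ and $n\ge\Lambda L(\langle t\rangle)$.*

*Proof.* We may assume $\varepsilon<1$. Choose $a$ with $e^{-a^2/2}\le\varepsilon/2$. By Lemma 5 there is $\Lambda$ such that $a\le rb_{\Lambda L(r)}\le C_\Lambda$ for all $r\le D$. As $r\to0$ we have $L(r)\to\infty$. So Lemma 6 gives $\Gamma_{\Lambda L(r)}(r)\le\varepsilon$ for all $r$ in some interval $(0,r_0)$.

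Since $\Gamma_n=1$ on $H$, the group $H$ is discrete. By Lemma 7 and monotonicity, the assertion holds when $\langle t\rangle<r_0$. On the compact set $\{|t|\le D,\ \langle t\rangle\ge r_0\}$, Lemma 7 and Dini's theorem give $\Gamma_n\to0$ uniformly. Enlarge $\Lambda$ accordingly. ∎

Fix $D_0\in(0,1]$ such that $\langle t\rangle=|t|$ for $|t|\le D_0$.

## 4. A mean-square estimate

In this section $|t|\le D$, $t\notin H$, $L=L(\langle t\rangle)$ and $W_k=e^{itS_k}$. Constants are uniform in $t$. Let
$$M(K)=\sup\Big\{E\Big|\sum_{k=1}^Kc_kW_k\Big|^2:\ \sum|c_k|^2\le1\Big\}.$$
This is the norm of the Gram matrix of any $K$ consecutive $W_k$. It is nondecreasing in $K$, and $M(K)\le K$.

Put $\theta=1/4$ in case (α). In case (β) put $\theta=1/2+\varepsilon$, with a small fixed $\varepsilon>0$ to be chosen below.

**Lemma 9.** *For $K\ge L$, $M(K)\le CL(K/L)^\theta$.*

*Proof.* Let $e(K)=16\alpha(K)$ in case (α) and $e(K)=\beta_\kappa(K)$ in case (β). In both cases $Ke(K)\le CK^\theta$. For bounded nonnegative functions $U,U'$ of two blocks at distance at least $K$, (5) or (6) gives
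$$E[UU']\le\kappa\,EU\,EU'+e(K)\|U\|_\infty\|U'\|_\infty. \tag{9}$$

Let $q=2^{10}$ and $\ell=4\kappa q$. By Lemma 8, choose $\Lambda$ so that $\Gamma_K(t)\le1/(2q\ell^2)$ for $K\ge\Lambda L$. Fix such a $K$ and write $M=M(K)$.

Split $\sum_{k\le qK}c_kW_k$ into $q$ consecutive sums $G_1,\dots,G_q$ of $K$ terms each. Let $s_i$ be the Euclidean norm of the coefficients of $G_i$. For $j\ge i+2$ write
$$G_i=s_iW_{iK}\,u,\qquad G_j=s_jW_{(j-1)K}\,v .$$
Here $u$ is $\mathcal P_{iK}$-measurable and $v$ is $\mathcal F_{(j-1)K}$-measurable. Both have $L^2$ norm at most $\sqrt M$ and are bounded by $\sqrt K$. Also
$$E[G_j\bar G_i]=s_is_j\,E\big[\bar u\,W_{(j-1)K}\overline{W_{iK}}\,v\big].$$

Truncate $u$ and $v$ at modulus $\ell\sqrt M$. The truncated expectation has modulus at most $\ell^2M\,\Gamma_K(t)$. Since $E|u|1_{\{|u|>\ell\sqrt M\}}\le\sqrt M/\ell$, and likewise for $v$, (9) bounds the truncation error by $2\kappa M/\ell+2Ke(K)$. Hence
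$$|E[G_j\bar G_i]|\le s_is_j\big(M/q+2Ke(K)\big).$$
The terms with $|i-j|\le1$ contribute at most $3M\sum s_i^2$ to $E|\sum G_i|^2$. Using $(\sum s_i)^2\le q\sum s_i^2$, we obtain
$$M(qK)\le4M(K)+CK^\theta\qquad(K\ge\Lambda L).$$
Since $M(\Lambda L)\le\Lambda L$ and $q^\theta>4$, iteration gives $M(q^j\Lambda L)\le CLq^{j\theta}$. Monotonicity completes the proof. ∎

Let $\eta(g)=4\sqrt{\alpha(g)}$ in case (α), and $\eta(g)=\beta_\kappa(g)$ in case (β). In both cases $\eta(g)=o(1/b_g)$, because a nonincreasing summable sequence is $o(1/g)$.

For $n\ge2K$ and $1\le k,l\le K$, put
$$A_k=e^{itS(k,K]},\qquad B_l=e^{itS(n,n+l]}.$$
For any coefficients $c_{kl}$, let $Y=\sum c_{kl}A_kB_l$. By stationarity,
$$\sum_{k,l}c_{kl}\,\varphi_{n+l-k}(t)=E\big[e^{itS(K,n]}\,Y\big].$$
The variable $Y$ depends on two blocks at distance at least $K$. In case (α), apply (5) to each term of $|Y|^2$. In case (β), apply (6) to $|Y|$. In both cases,
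$$\Big|\sum_{k,l}c_{kl}\,\varphi_{n+l-k}(t)\Big|\le E|Y|\le\kappa\,(E^\otimes|Y|^2)^{1/2}+\eta(K)\sum_{k,l}|c_{kl}|. \tag{10}$$

Put $\delta=0$ in case (α) and $\delta=1/48$ in case (β).

**Lemma 10.** *For all $n\ge1$,*
$$\frac1n\sum_{|j|<n}|\varphi_j(t)|^2\le C(\langle t\rangle b_n)^{-2+\delta}.$$

*Proof.* Under $E^\otimes$, the Gram matrix of the products $A_kB_l$ is the tensor product of two matrices of norm $M(K)$. Hence
$$E^\otimes|Y|^2\le M(K)^2\sum|c_{kl}|^2.$$
Use (10) with $2K$ in place of $n$ and with $c_{kl}=\overline{\varphi_{2K+l-k}(t)}$. Since $\sum|c_{kl}|\le K(\sum|c_{kl}|^2)^{1/2}$, we get
$$\Big(\sum_{k,l}|\varphi_{2K+l-k}(t)|^2\Big)^{1/2}\le\kappa M(K)+K\eta(K).$$
Each index $j$ with $|j-2K|\le K/2$ occurs at least $K/2$ times on the left. Thus
$$\frac1K\sum_{3K/2\le j\le5K/2}|\varphi_j(t)|^2\le C\Big(\frac{M(K)^2}{K^2}+\eta(K)^2\Big). \tag{11}$$

The lemma is trivial if $\langle t\rangle b_n<1$. Otherwise $n\ge L$, and we sum (11) over $L\le K\le n$. For $j\ge4$, the sum of $1/K$ over $2j/5\le K\le2j/3$ is bounded below by a positive constant. By Lemma 9,
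$$\sum_{|j|<n}|\varphi_j(t)|^2\le8L+C\sum_{K=L}^n\big((L/K)^{2-2\theta}+\eta(K)^2\big).$$

In case (α) the right side is at most $CL\le C\langle t\rangle^{-2}$, as required.

In case (β), $\eta(K)^2\le CK^{-1+2\varepsilon}$, so the right side is at most $Cn(L/n)^{1-2\varepsilon}$. Moreover,
$$\langle t\rangle b_n\le Cb_n/b_L\le C(n/L)^{1/2+\varepsilon}.$$
Choose $\varepsilon$ so that $(1-2\varepsilon)/(1/2+\varepsilon)\ge2-\delta$. ∎

## 5. Proof of the Fourier estimate (3)

### The sliding window

Let $n$ be large. Put $K=\lfloor n/2\rfloor$, $Z=S(K,n]$ and
$$V(t)=\frac1K\sum_{k=1}^Ke^{itS(k,K]}\,e^{itS(n,n+k]}.$$
By stationarity and Lemma 10, for $|t|\le D$ and $t\notin H$,
$$\varphi_n(t)=E[e^{itZ}V(t)],\qquad E^\otimes|V(t)|^2=\frac1{K^2}\sum_{k,l=1}^K|\varphi_{k-l}(t)|^2\le C(\langle t\rangle b_n)^{-2+\delta}. \tag{12}$$
Together with (10), $\eta(K)=o(1/b_n)$ and $|\varphi_n|\le1$, this gives the crude bound $|\varphi_n(t)|\le C(\langle t\rangle b_n)^{-1/2}$. By (7),
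$$\sup_zP(|S_n-z|\le R)\le C(R/b_n)^{1/2}\qquad(R\ge1/D). \tag{13}$$
Indeed, (7) gives this for $R\ge1/D_0$, and monotonicity in $R$ gives the remaining range.

### Localization

Let $1/b_n\le r\le D$ and put $N=rb_n$. The set $\{|t|\le D,\ r\le\langle t\rangle\le2r\}$ is a union of at most $C$ intervals of length at most $r$. Let $J$ be one of them.

Choose a measurable $\omega$ with $|\omega|\le1$ and $\omega\varphi_n=|\varphi_n|$. Define a random function and a random variable by
$$f(y)=\int_J\omega(t)V(t)e^{ity}\,dt,\qquad \Theta=r\int_J|V(t)|^2\,dt .$$
By (12), Cauchy–Schwarz and Plancherel,
$$I_J:=\int_J|\varphi_n|=Ef(Z),\qquad \|f\|_\infty^2\le\Theta\le r^2,\qquad r\int|f|^2\le2\pi\Theta, \tag{14}$$
and
$$E^\otimes\Theta\le Cb_n^{-2}N^\delta. \tag{15}$$

Take an integer $1\le g\le n/8$ and a number $R\ge1/r$. Let $w(y)=(1+y^2)^{-1}$, and put
$$Z'=S(K+g,n-g],\qquad \Psi=r\int|f(z)|^2\,w\Big(\frac{z-Z'}R\Big)dz,\qquad \mathcal B=\{|Z-Z'|>2R\}.$$
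Then $P(\mathcal B)\le2P(|S_g|>R)$. We claim that
$$|f(Z)|^2\le C\Psi\quad\text{outside }\mathcal B. \tag{16}$$

To see this, fix a Schwartz function $\chi$ whose transform $\hat\chi(t)=\int\chi(y)e^{-ity}dy$ has compact support and equals $1$ on $[-1,1]$. For $t_0\in J$,
$$f(y)=\int f(z)\,r\chi(r(y-z))\,e^{it_0(y-z)}\,dz .$$
By Cauchy–Schwarz and $R\ge1/r$,
$$|f(y)|^2\le Cr\int|f(z)|^2\,w\Big(\frac{z-y}R\Big)dz.$$
Since $w(y+c)\le Cw(y)$ for $|c|\le2$, (16) follows.

The variable $\Psi$ depends on three blocks, indexed by $(0,K]$, $(K+g,n-g]$ and $(n,n+K]$. When they are made independent, $Z'$ is independent of $f$. The sum $Z'$ has at least $n/4$ terms. So (13), applied on consecutive intervals of length $R$, gives
$$\sup_zE\,w\big((z-Z')/R\big)\le C(R/b_n)^{1/2}.$$
With (14) and (15), this yields
$$E^\otimes\Psi\le Cb_n^{-2}N^\delta(R/b_n)^{1/2}. \tag{17}$$

### Case (α)

The Fourier transform of $w$ is $\pi e^{-|t|}$. Therefore
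$$\Psi=\pi rR\iint_{J\times J}\omega(t)\overline{\omega(t')}\,e^{-R|t-t'|}\;V(t)\overline{V(t')}\,e^{i(t-t')Z'}\,dt\,dt' .$$
The variable $V(t)\overline{V(t')}e^{i(t-t')Z'}$ is an average of products of three functions of modulus one, one for each block. By (5),
$$E\Psi\le E^\otimes\Psi+Cr^2\alpha(g).$$
Similarly $E\Theta\le E^\otimes\Theta+16r^2\alpha(K)\le C/n$. Chebyshev's inequality gives $P(\mathcal B)\le Cg/R^2$.

By (14) and (16), $I_J\le C(E\Psi)^{1/2}+(E\Theta\cdot P(\mathcal B))^{1/2}$. Hence
$$\sqrt n\,I_J\le C\Big[\Big(\frac R{\sqrt n}\Big)^{1/4}+r\sqrt{n\alpha(g)}+\frac{\sqrt g}R\Big]. \tag{18}$$

Fix $0<\varepsilon<1/(16D)$, and take
$$g=\lceil\varepsilon rn\rceil,\qquad R=\max\{1/r,\ (\varepsilon r)^{1/4}\sqrt n\}.$$
Uniformly in $r\in[1/b_n,D]$ we have $g\to\infty$, so $g\alpha(g)\to0$. For large $n$, also $g\le2\varepsilon rn\le n/8$. Then (18) gives
$$\sqrt n\,I_J\le CN^{-1/4}+C(\varepsilon r)^{1/16}+(r/\varepsilon)^{1/2}\,o(1),$$
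where $C$ does not depend on $\varepsilon$ and $o(1)$ is uniform in $r$.

Sum over $J$ and over $r=2^ja/b_n\le D$, $j\ge0$. The upper limit in (3) is at most $Ca^{-1/4}+C\varepsilon^{1/16}$. Let $\varepsilon\to0$ and $a\to\infty$.

### Case (β)

Take
$$g=\lceil N^{1/4}\rceil,\qquad R=b_nN^{-1/2},\qquad \ell=N^{1/24}/b_n .$$
Since $1\le N\le Db_n$, we have $R\ge1/r$ and $R\ge N^{1/2}/D$. Also $g\le n/8$ for large $n$. By Markov's inequality and Lemma 5,
$$P(\mathcal B)\le CN^{-1/4},\qquad \beta_\kappa(g)\le Cg^{-1/3}\le CN^{-1/12}.$$
From (14) and (16),
$$|f(Z)|\le\min(C\Psi^{1/2},\ell)+\ell\,1_{\mathcal B}+\Theta^{1/2}1_{\{\Theta>\ell^2\}}.$$
Apply (6) with three blocks to the first term. Apply (6) with the two outer blocks to the last term, which is at most $r$. This gives
$$I_J\le C(E^\otimes\Psi)^{1/2}+C\ell\beta_\kappa(g)+\ell P(\mathcal B)+\kappa\,\ell^{-1}E^\otimes\Theta+r\beta_\kappa(K).$$
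By (15), (17) and $\delta=1/48$,
$$b_nI_J\le C\big(N^{\delta/2-1/8}+N^{-1/24}+N^{\delta-1/24}\big)+rb_n\beta_\kappa(K)\le CN^{-1/48}+r\cdot o(1).$$
Summing as before bounds the upper limit in (3) by $Ca^{-1/48}$. This proves (3). ∎

## 6. The local limit theorem

**End of the proof of Theorem 1.** The form of $H$ follows from Lemma 8. Let $\tau\in H$. By (8) and Lemmas 6 and 7, locally uniformly in $s$,
$$\varphi_n(\tau+s/b_n)=\lambda^n|Eh|^2e^{-s^2/2}+o(1)=\varphi_n(\tau)e^{-s^2/2}+o(1). \tag{19}$$

First let $F$ be a Schwartz function with $\hat F$ compactly supported. Then
$$b_nEF(S_n-x)=\frac{b_n}{2\pi}\int\hat F(t)\varphi_n(t)e^{-itx}\,dt.$$
Use (3) where $\langle t\rangle\ge a/b_n$ and (19) elsewhere, and then let $a\to\infty$. Uniformly in $x$,
$$b_nEF(S_n-x)=\mathfrak n(x/b_n)\sum_{\tau\in H}\hat F(\tau)\varphi_n(\tau)e^{-i\tau x}+o(1). \tag{20}$$
The sum is finite. It equals $EF^H(S_n-x)$, directly if $H=\{0\}$ and by Poisson summation otherwise. So (4) holds for such $F$.

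Next, (3) gives $b_n\int_{-1}^1|\varphi_n|\le C$. By (7),
$$\sup_xb_nE\,w(S_n-x)\le C.$$
The function $w^H$ is bounded as well. For $F\in C_c(\mathbb R)$, let $F_k=F*\big(k\chi(k\,\cdot)\big)$. These are Schwartz functions with compactly supported transforms, and $\sup|F-F_k|/w\to0$. So (4) passes from $F_k$ to $F$. ∎

**Proof of Corollary 2.** (a) If $\varphi_n(t)\to0$ for all $t\ne0$, only $\tau=0$ survives in (20). The same approximation extends the conclusion to $C_c(\mathbb R)$.

Conversely, assume the local limit theorem and fix $t\ne0$. Take $Y$ independent of the sequence, with a density in $C_c(\mathbb R)$ and $Ee^{itY}\neq0$. The density of $(S_n+Y)/b_n$ converges to $\mathfrak n$ pointwise, and hence in $L^1$ by Scheffé's lemma. Thus $\varphi_n(t)Ee^{itY}=e^{-t^2b_n^2/2}+o(1)\to0$.

(b) Here $2\pi\in H$, so $d$ is a positive integer. Take $F$ supported in $(-1,1)$ with $F(0)=1$. Then (4) says that, uniformly in $x\in\mathbb Z$,
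$$b_nP(S_n=x)=d\,P(S_n\equiv x\bmod d)\,\mathfrak n(x/b_n)+o(1).$$
This proves sufficiency. Conversely, the local limit theorem and Scheffé's lemma give $\sum_x|P(S_n=x)-b_n^{-1}\mathfrak n(x/b_n)|\to0$. This implies asymptotic uniformity modulo every integer.

(c) By Lemma 7, any $h$ in (2) is measurable for both σ-fields. It is therefore constant, and so is $e^{itX_1}$. The reverse inclusion is immediate. ∎

## 7. Sharpness: proof of Proposition 3

Let $(\tau_j)$ be i.i.d. nonnegative integers with $P(\tau_j\ge k)=\frac12k^{-3/2}$ for $k\ge1$. Let $(\epsilon_k)$ be i.i.d., uniform on $\{-1,0,1\}$, and independent of $(\tau_j)$. Put
$$I_k=\prod_{j<k}1_{\{\tau_j<k-j\}},\qquad X_k=I_k\epsilon_k .$$
Then $p_0=EI_0=\prod_{k\ge1}(1-\frac12k^{-3/2})>0$. The event
$$\mathcal E_n=\{\tau_j\ge n-j\text{ for some }j<0\}$$
has probability $1-\prod_{k>n}(1-\frac12k^{-3/2})\sim n^{-1/2}$.

Outside $\mathcal E_n$, the sequence $(X_k)_{k\ge n}$ agrees with the one obtained by ignoring all $\tau_j$ with $j<0$. That sequence is independent of $(X_k)_{k\le0}$. Hence $\beta(n)\le2P(\mathcal E_n)=O(n^{-1/2})$.

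Given $(I_k)$, the sum $S_n$ consists of $N_n=I_1+\dots+I_n$ independent copies of $\epsilon_0$. By the ergodic theorem, $N_n/n\to p_0$. So the CLT holds with $\sigma^2=2p_0/3$, and $S_n$ is asymptotically uniform modulo every integer.

On $\mathcal E_n$ we have $N_n=S_n=0$. Apply the classical local limit theorem on the disjoint event where $N_n/n$ is close to $p_0$. This gives
$$\liminf_n\ \sigma\sqrt n\,P(S_n=0)\ge\mathfrak n(0)+\sigma>\mathfrak n(0).\qquad∎$$

## 8. Proof of Theorem 4

We may assume $p=3+\gamma$ with $0<\gamma\le1$. We use Davydov's inequality [Br]: for functions $U,U'$ of two blocks at distance $g$,
$$|\operatorname{Cov}(U,U')|\le C\alpha(g)^{1-1/a-1/b}\|U\|_a\|U'\|_b\qquad(1/a+1/b<1).$$
In $EX_jX_k$ or $EX_jX_kX_l$, splitting at the largest gap isolates one centered variable. So these moments decay faster than every power of the diameter of the index set. In particular,
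$$ES_n^2=\sigma^2n+O(1),\qquad ES_n^3=\mu n+O(1).$$
Condition (1) holds, so Theorem 1 applies in case (α). Put $t_n=n^{-1/20}$.

### High frequencies

For $r\ge t_n$, apply (18) with $g=\lceil n^{1/4}\rceil$ and $R=n^{1/4}$. This gives $\sqrt n\,I_J\le Cn^{-1/16}$. Summing over dyadic $r$,
$$\int_{t_n}^{D_0}|\varphi_n(t)|\,\frac{dt}t\le Cn^{-1/2-1/16}\,t_n^{-1}=o(n^{-1/2}). \tag{21}$$

### Low frequencies

Let $0\le t\le t_n$, $m=\lfloor n^{\gamma/80}\rfloor$, $\varepsilon_n=n^{-\gamma/80}$ and $q=160$. Then $\alpha(m)$ decays faster than every power of $n$, and
$$(tm)^{2+\gamma}\le\varepsilon_nt^2,\qquad (tm)^{q/2}\le n^{-3},\qquad m^3t_n\to0 .$$

For $1\le k\le n$, let $S_{k,j}$ be the sum of those $X_l$ with $1\le l\le n$ and $|l-k|\ge jm$. Thus $S_{k,0}=S_n$. Suppressing $k$, put
$$U_j=S_{k,j-1}-S_{k,j},\qquad \Delta_j=e^{itU_j}-1.$$
Then $\|U_j\|_p\le Cm$, and
$$e^{itS_n}=\sum_{j=0}^{q-1}\Delta_1\cdots\Delta_j\,e^{itS_{k,j+1}}+\Delta_1\cdots\Delta_q\,e^{itS_{k,q}}. \tag{22}$$
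We insert this into $\varphi_n'(t)=i\sum_kE[X_ke^{itS_n}]$.

*The last term of (22).* For even $j$, split $U_j=U_j^-+U_j^+$ into its parts to the left and right of $k$. These parts are sums over intervals at mutual distance at least $m$, and
$$|\Delta_j|^2\le2|e^{itU_j^-}-1|^2+2|e^{itU_j^+}-1|^2.$$
Expanding the product and using (5),
$$E|X_k\Delta_1\cdots\Delta_q|\le C\Big(E\prod_{j\le q,\ j\text{ even}}|\Delta_j|^2\Big)^{1/2}\le C\big((tm)^q+\alpha(m)\big)^{1/2}=O(n^{-3}).$$

*The other terms.* The variable $e^{itS_{k,j+1}}$ is the product of a left factor and a right factor. Each lies at distance at least $m$ from the coordinates of $X_k\Delta_1\cdots\Delta_j$. Davydov's inequality therefore factorizes the expectation with error $O(n^{-3})$. Put
$$c_{kj}=E[X_k\Delta_1\cdots\Delta_j],\qquad Y_{kj}=e^{-it(U_1+\dots+U_{j+1})}.$$
Since $c_{k0}=0$,
$$\varphi_n'(t)=i\sum_{j=1}^{q-1}\sum_{k=1}^nc_{kj}\,E[e^{itS_n}Y_{kj}]+O(n^{-2}). \tag{23}$$

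Taylor's formula and Hölder's inequality give, each with error $O((tm)^{2+\gamma})$,
$$c_{k1}\approx it\,EX_kU_1-\tfrac12t^2EX_kU_1^2,\qquad c_{k2}\approx-t^2EX_kU_1U_2,\qquad c_{kj}\approx0\quad(j\ge3).$$
The decay of the mixed moments gives
$$EX_kU_1=EX_kS_n+O(n^{-3}),\qquad EX_k(U_1^2+2U_1U_2)=EX_kS_n^2+O(n^{-3}).$$
Also $|c_{kj}|\le Ctm$ and $EY_{kj}=1+O((tm)^2)$. Consequently
$$i\sum_{j,k}c_{kj}\,EY_{kj}=-\sigma^2nt-\tfrac i2\mu nt^2+O(\varepsilon_nnt^2+t+n^{-2}).$$

Next, $\operatorname{Var}Y_{kj}\le C(tm)^2$, and $\operatorname{Cov}(Y_{kj},Y_{k'j})=O(\alpha(m))$ when $|k-k'|\ge(2q+1)m$. Hence
$$\Big\|\sum_kc_{kj}(Y_{kj}-EY_{kj})\Big\|_2\le C\big(\sqrt n\,m^3t^2+n^{-2}\big).$$

Thus (23) becomes
$$\varphi_n'=\big(-\sigma^2nt-\tfrac i2\mu nt^2+\theta_1\big)\varphi_n+\theta_2,$$
with measurable functions $\theta_1,\theta_2$ satisfying
$$|\theta_1(t)|\le C(\varepsilon_nnt^2+t),\qquad|\theta_2(t)|\le C(\sqrt n\,m^3t^2+n^{-2}).$$
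For large $n$, the coefficient of $\varphi_n$ has real part at most $-\sigma^2nt/2$. Put $G_n(t)=\exp(-\sigma^2nt^2/2-i\mu nt^3/6)$. Variation of constants gives
$$\begin{aligned}|\varphi_n(t)-G_n(t)|&\le\int_0^te^{-\sigma^2n(t^2-s^2)/4}\big(|\theta_1(s)G_n(s)|+|\theta_2(s)|\big)\,ds\\&\le C(\varepsilon_nnt^3+t^2)e^{-\sigma^2nt^2/4}+Cm^3t\,n^{-1/2}+Ct\,n^{-2}.\end{aligned}$$
Therefore
$$\int_0^{t_n}|\varphi_n(t)-G_n(t)|\,\frac{dt}t=o(n^{-1/2}). \tag{24}$$

### Smoothing

Let $\widetilde G_n(t)=e^{-\sigma^2nt^2/2}(1-i\mu nt^3/6)$. On the scale of $S_n$, this is the Fourier–Stieltjes transform of the Edgeworth approximation in the theorem. We have $|G_n-\widetilde G_n|\le Cn^2t^6e^{-\sigma^2nt^2/2}$. So (21) and (24) give
$$\int_0^{D}|\varphi_n(t)-\widetilde G_n(t)|\,\frac{dt}t=o(n^{-1/2}) \tag{25}$$
for $D=D_0$.

Esseen's smoothing inequality [P] bounds the uniform error of the Edgeworth approximation by a constant times the integral in (25), plus $C/(D\sqrt n)$. These constants do not depend on $D$. The Edgeworth correction is itself $O(n^{-1/2})$, so the first assertion follows.

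Now suppose that $\varphi_n(t)\to0$ for all $t\ne0$. Then (3) and (19) give $\int_{D_0}^D|\varphi_n|=o(n^{-1/2})$ for every $D$. Hence (25) holds for every $D$. Letting $n\to\infty$ and then $D\to\infty$ proves the second assertion. ∎
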